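\documentclass[12pt, reqno]{amsart}
\usepackage{amsthm, amssymb, amsmath}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{DesLem}{Descent Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem*{define*}{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\hh}{\hat{h}}
\newcommand{\hmin}{h_{\min}}
\newcommand{\Kv}{\overline{K}_v}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dR}{\mathrm{dR}}

\title{The Lang--Silverman conjecture in positive characteristic}
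\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a polarized abelian variety of dimension $g$ over the function field $K$ of a curve, and let $P\in A(K)$ generate a Zariski dense subgroup. The Lang--Silverman conjecture, recently proved when $K$ has characteristic zero, predicts that the N\'eron--Tate height of $P$ is at least a constant multiple of the Faltings height of $A$. We show that in characteristic $p>0$ this is false for every $g\geq 2$, and that it becomes true once the Faltings height is replaced by its minimum on the isogeny class of $A$.

The constant depends only on $g$, $p$ and the gonality of the curve, and the height of $P$ is also bounded below by a constant multiple of the degree of the conductor. No assumption is made on $p$, on the reduction or the $p$-rank of $A$, or on its Kodaira--Spencer map.
\end{abstract}

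\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field, and let $K=k(B)$ be the function field of a smooth projective curve of genus $g_K$. Unless we say otherwise, $k$ has characteristic $p>0$. Each place $v$ of $K$ is normalized so that $v(K^\times)=\ZZ$, and heights are computed with these valuations. Let $A$ be an abelian variety of dimension $g$ over $K$ with a polarization $\lambda$. We write $\hh_\lambda$ for the N\'eron--Tate height of any symmetric line bundle on $A_{\overline K}$ inducing $\lambda$. If $A$ becomes semistable over a finite extension $K'$, and $\omega$ is the Hodge bundle of its N\'eron model there, then
\[
h(A)=\frac{\deg\omega}{[K':K]}\geq 0
\]
is the stable Faltings height. We write $f(A)=\sum_v f_v(A)$ for the degree of the conductor. (A global function field is brought into this setting by extending its constants.)

Lang \cite{Lang} conjectured for elliptic curves over number fields, and Silverman \cite{Silverman} in all dimensions, that
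\begin{equation}\label{Eq: LS}
\hh_\lambda(P)\geq c(g,K)\,h(A),\qquad c(g,K)>0,
\end{equation}
whenever $P\in A(K)$ and $\ZZ P$ is Zariski dense in $A$. Over function fields of characteristic zero, Hindry and Silverman \cite{HS} proved this for $g=1$. Looper and Yap \cite{LY} recently proved it for all $g$, with a constant depending only on $g$ and the gonality of $B$, and Gao and Gu \cite{GG} gave a second proof with explicit constants. In characteristic $p$ there are results for elliptic curves \cite{GS, Pacheco, Naskrecki, GG}. For $g\geq 2$, the general lower bounds known to us tend to zero as $h(A)$ grows \cite{HP}.

This paper answers two questions about the case of characteristic $p$:
\begin{enumerate}
\item\label{Q1} for which $g$ is the inequality \eqref{Eq: LS} true?
\item\label{Q2} when it is false, what uniform lower bound takes its place?
\end{enumerate}

The proof of Looper and Yap rests on the Arakelov inequality, which bounds $h(A)$ in terms of the genus and the bad reduction. They suggest that the case of characteristic $p$ should follow from a conjectural analogue of that inequality. The difficulty is that inseparable isogenies can make $h(A)$ arbitrarily large without changing the reduction. For elliptic curves one can undo them, because they are powers of Frobenius. In higher dimension there are many others: for a non-isotrivial elliptic curve $E$ one has the surfaces $E\times E^{(p^n)}$, and for a supersingular one there are the families of Moret-Bailly \cite{MB81}. This leads to the following invariant.

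\begin{define*}
The \textbf{minimal height} $\hmin(A)$ is the least value of $h(A')$ among the abelian varieties $A'$ that are $K$-isogenous to $A$. For $P\in A(K)$, we write $A_P$ for the identity component of the Zariski closure of $\ZZ P$.
\end{define*}

Passing to an isogenous variety of small height is of no use for \eqref{Eq: LS} unless the point $P$ can be carried along without increasing its height. In \S\ref{Sec: Descent} we show that this can always be done.

\begin{DesLem}
Let $A$ be an abelian variety of dimension $g$ over $K$. There is a purely inseparable isogeny $\psi\colon A'\to A$ over $K$ such that $\psi\colon A'(K)\to A(K)$ is bijective and
\[
h(A')\leq 4g^2(2p)^{2g+1}\big(g_K+f(A)\big).
\]
\end{DesLem}

Our main result, proved in \S\ref{Sec: Main}, answers question \eqref{Q2}.

\begin{thm}\label{Thm: Main}
For every prime $p$ and all integers $g,\gamma\geq1$ there is a constant $c=c(g,p,\gamma)>0$ with the following property. Let $K=k(B)$ have characteristic $p$ and gonality at most $\gamma$, and let $(A,\lambda)$ be a polarized abelian variety of dimension $g$ over $K$. If $P\in A(K)$ and $\hh_\lambda(P)\neq 0$, then
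\[
\hh_\lambda(P)\geq c\,\max\big\{1,\ \hmin(A_P),\ f(A_P)\big\}.
\]
\end{thm}

\begin{remark}
If $A$ has trivial $K/k$-trace, then only torsion points have height zero, by the Lang--N\'eron theorem. If moreover $\ZZ P$ is Zariski dense, we obtain $\hh_\lambda(P)\geq c\max\{1,\hmin(A)\}$. In characteristic zero $h$ is constant on isogeny classes, so there the same statement is exactly the theorem of Looper and Yap.
\end{remark}

\begin{remark}
We do not know whether $c$ can be taken independent of $p$.
\end{remark}

In \S\ref{Sec: Examples} we answer question \eqref{Q1}. In particular, $\hmin$ cannot be replaced by $h$ in Theorem~\ref{Thm: Main}.

\begin{thm}\label{Thm: Literal}
Let $p$ be any prime.
\begin{enumerate}
\item[(a)] For $g=1$, inequality \eqref{Eq: LS} holds with a constant depending only on $p$ and $g_K$.
\item[(b)] For every $g\geq2$ there are ordinary principally polarized abelian varieties $(A_n,\lambda_n)$ of dimension $g$ over $\FF_p(t)$, with no isotrivial factor, and rational points $P_n$ with $\ZZ P_n$ Zariski dense, such that
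\[
h(A_n)\to\infty\qquad\text{and}\qquad \hh_{\lambda_n}(P_n)=O\big(h(A_n)^{1/g}\big).
\]
\end{enumerate}
\end{thm}

The Descent Lemma bounds a height by a conductor. The other ingredient of Theorem~\ref{Thm: Main} is an inequality in the opposite direction, which is valid over every base curve.

\begin{prop}\label{Prop: Conductor}
For every $\varepsilon>0$ there is a constant $C=C(g,p,\varepsilon)$ with the following property. If $(A,\lambda)$ is a polarized abelian variety of dimension at most $g$ over $K$ and $P\in A(K)$, then there are an integer $1\leq e\leq C$ and an abelian subvariety $Y\subset A$ over $K$ such that $eP\in Y(K)$ and
\[
f(Y)\leq \varepsilon\, h(A)+C\,\hh_\lambda(P).
\]
\end{prop}

Section~\ref{Sec: Uniform} prepares for the proof of Proposition~\ref{Prop: Conductor}, which is given in \S\ref{Sec: Conductor}. The plan of playing bad reduction against the equidistribution of small points is that of \cite{HS, LY}, and Zarhin's trick and Weil restriction are used in \cite{LY} as well. We measure equidistribution with determinants in dynamically defined bases, which are due to Baker \cite{Baker} on the line and to Looper \cite{Looper} in general. Our local argument is different. It uses translations by torsion points to treat multiplicative, additive and wildly ramified reduction together.

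The proof of the Descent Lemma uses Harder--Narasimhan filtrations to select subgroup schemes of height one, a technique of R\"ossler \cite{Rossler} and Yuan \cite{Yuan}. It also uses the Artin--Milne map \cite{AM}, whose poles R\"ossler showed to be logarithmic. We apply the filtration to de Rham cohomology, and use it to produce isogenies \emph{into} $A$.

Throughout, $\ell=3$ if $p\neq3$ and $\ell=5$ if $p=3$. We often use the fact that an abelian subvariety of $A_{\overline K}$ is defined over the separable closure of $K$, and hence over $K$ if it is Galois stable.

\section{Proof of the Descent Lemma}\label{Sec: Descent}

\subsection{Conductors and differents}
For $m$ prime to $p$, let $\rho_v(A,m)$ be the valuation of the different of $K_v(A[m])/K_v$, computed with the extension of $v$. In terms of the ramification groups $G_i$ of this extension,
\[
\rho_v(A,m)=\sum_{i\geq0}\frac{|G_i|-1}{|G_0|}.
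\]
It is therefore at least $1/2$ when it is nonzero. Taking $m=\ell$, the conductor exponent is
\[
f_v(A)=\operatorname{codim}\,(V_\ell A)^{I_v}+\sum_{i\geq1}\frac{|G_i|}{|G_0|}\operatorname{codim}A[\ell]^{G_i},
\]
where $I_v$ is the inertia group \cite[Exp.~IX]{SGA7}. It vanishes exactly at the places of good reduction. It is invariant under isogeny and additive in products, so it does not increase on passing to an abelian subvariety or a quotient. We also have $f(A_{K'})\leq[K':K]f(A)$ for every finite separable extension $K'/K$. Comparing the two displayed formulas term by term gives
\begin{equation}\label{Eq: rho f}
\rho_v(A,\ell)\leq f_v(A)\leq 2g+4g\,\rho_v(A,\ell).
\end{equation}

For the rest of this section put $K'=K(A[\ell])=k(B')$. By Raynaud's criterion, $A$ is semistable over $K'$. Let $\cA\to B'$ be the identity component of its N\'eron model, $\omega$ the Hodge bundle, and $S\subset B'$ the set of points of bad reduction. The Hurwitz formula and \eqref{Eq: rho f} give
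\[
\chi:=\max\{0,\deg\Omega_{B'}(S)\}\leq 2[K':K]\big(g_K+f(A)\big).
\]
A purely inseparable isogeny changes none of $K'$, $S$, $\chi$. Since $\deg\omega$ is an integer, the Descent Lemma follows by repeated application of the next statement.

\begin{prop}\label{Prop: Step}
If $\deg\omega>2g^2(2p)^{2g+1}\chi$, then there is a purely inseparable isogeny $\psi\colon A'\to A$ over $K$ that is bijective on $K$-points and satisfies $h(A')<h(A)$.
\end{prop}

The proof occupies the next three subsections.

\subsection{A horizontal subbundle}
For a vector bundle $E$ on $B'$, let $E^{(p)}$ be its Frobenius pullback, and let $\mu_{\min}(E)$ and $\mu_{\max}(E)$ be its extreme Harder--Narasimhan slopes. We need two known facts.
\begin{enumerate}
\item[(i)] The space $H^1_{\dR}(A_{K'})$ extends canonically to a vector bundle $H$ of rank $2g$ on $B'$ that contains $\omega$ as a subbundle. The Gauss--Manin connection extends to $\nabla\colon H\to H\otimes\Omega_{B'}(S)$. Frobenius and Verschiebung induce horizontal maps $F\colon H^{(p)}\to H$ and $V\colon H\to H^{(p)}$, where $H^{(p)}$ has its canonical connection. (This is the logarithmic Dieudonn\'e crystal of $A$ evaluated on $B'$; see \cite[\S\S4--5]{KT}, and also \cite[I.5]{MM} and \cite[III.9]{FC}.) On the generic fiber $\ker F=\omega^{(p)}$ and $VF=0$, and $V|_\omega$ is the transpose of the $p$-th power map of $\Lie A$ \cite{Oda}.
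\item[(ii)] If $E$ has rank at most $2g$, then by \cite{SB, Sun}
\[
\mu_{\max}(E^{(p)})\leq p\,\mu_{\max}(E)+2g\chi,\qquad \mu_{\min}(E^{(p)})\geq p\,\mu_{\min}(E)-2g\chi.
\]
\end{enumerate}

\begin{lemma}\label{Lem: E}
Under the hypothesis of Proposition~\ref{Prop: Step}, there is a nonzero subbundle $E\subset\omega$, stable under $\nabla$ and $\Gal(K'/K)$, such that $V(E)\subset E^{(p)}$ and $\mu_{\min}(E)>\chi$.
\end{lemma}

\begin{proof}
Put $\mu=\mu_{\max}(H)\geq(\deg\omega)/g>0$. The bundle $H$ has at most $2g-1$ slopes other than $\mu$. Hence one of the $2g$ disjoint intervals
\[
\big(\mu(2p)^{-j-1},\ \mu(2p)^{-j}\big],\qquad 1\leq j\leq 2g,
\]
contains no slope. Write it as $(a,2pa]$. The hypothesis gives $a>2g\chi$. Let $E_0\neq0$ be the step of the Harder--Narasimhan filtration with
\[
\mu_{\min}(E_0)>2pa,\qquad \mu_{\max}(H/E_0)\leq a.
\]
The maps $\nabla$ and $V$ induce $\OO_{B'}$-linear maps from $E_0$ to $(H/E_0)\otimes\Omega_{B'}(S)$ and to $(H/E_0)^{(p)}$. The slopes of these targets are at most $2a$ and $(p+1)a$, so both maps vanish. Thus $E_0$ is horizontal and $V(E_0)\subset E_0^{(p)}$.

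Define $E_{i+1}$ to be the saturation of $F(E_i^{(p)})$ in $H$. It is horizontal and killed by $V$. As long as it is nonzero, (ii) gives
\[
\mu_{\min}(E_{i+1})\geq p\,\mu_{\min}(E_i)-a\geq\mu_{\min}(E_i)+a.
\]
These slopes cannot exceed $\mu$, so there is a last nonzero term $E$. Then $F(E^{(p)})=0$, which means that $E\subset\omega$. The construction is invariant under $\Gal(K'/K)$.
\end{proof}

\subsection{Construction of the isogeny}
Let $r$ be the rank of $E$, and let $\fg=E^\perp\subset\Lie\cA$. Since $V(E)\subset E^{(p)}$, the subbundle $\fg$ is closed under $p$-th powers. Its generic fiber descends to $K$, and so it is the Lie algebra of a subgroup scheme of $A$ that is killed by Frobenius and has order $p^{g-r}$. Let $\tilde A$ be the quotient. The relative Frobenius $F_A$ factors as
\[
A\xrightarrow{\ \varphi\ }\tilde A\xrightarrow{\ \varphi'\ }A^{(p)},
\]
and $\varphi^{(p)}\varphi'=F_{\tilde A}$.

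Both isogenies extend to flat homomorphisms of the semiabelian models over $B'$. Their kernels are flat and generically killed by Frobenius. They are therefore finite flat group schemes killed by Frobenius, of orders $p^{g-r}$ and $p^r$. It follows that $d\varphi$ and $d\varphi'$ have ranks $r$ and $g-r$ on every fiber. The composites $d\varphi'\,d\varphi$ and $d\varphi^{(p)}d\varphi'$ vanish, so we obtain an exact sequence of vector bundles
\begin{equation}\label{Eq: Lie}
0\longrightarrow E^\vee=(\Lie\cA)/\fg\xrightarrow{\ d\varphi\ }\Lie\tilde\cA\xrightarrow{\ d\varphi'\ }\fg^{(p)}\longrightarrow0 .
\end{equation}
In particular the Hodge bundle $\tilde\omega$ of $\tilde\cA$ has degree
\begin{equation}\label{Eq: Degree}
\deg\tilde\omega=p\deg\omega-(p-1)\deg E<p\deg\omega .
\end{equation}
(For this formula see also \cite{Yuan, GLP}.)

We next show that $\tilde A$ is defined over $K^p$. On generic fibers, the map $\varphi^*\colon H^1_{\dR}(\tilde A)\to H^1_{\dR}(A)$ is horizontal and sends $\tilde\omega$ into $E$. Over the perfect closure of $K$, it is the reduction modulo $p$ of an injection of Dieudonn\'e modules whose cokernel has length $g-r$. Its kernel therefore has dimension at most $g-r$. So the preimage of $E$ has dimension at most $g$, and must equal $\tilde\omega$. Since $E$ is horizontal, so is $\tilde\omega$. Equivalently, the Kodaira--Spencer class of $\tilde A$ in $H^1(\tilde A,T_{\tilde A})=\Hom(\tilde\omega,H^1(\tilde A,\OO))$ is zero.

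Choose $t\in K\smallsetminus K^p$. The vanishing of this class means that $d/dt$ lifts to a derivation $D$ of $\OO_{\tilde A}$. After subtracting an invariant vector field, we may assume that $D$ preserves the ideal of the origin. Then $D^p$ is a $K$-linear vector field on $\tilde A$ that vanishes at the origin, so $D^p=0$. By Jacobson--Cartier descent, $\ker D$ is the structure sheaf of a variety $A^\flat$ over $K^p$ with $A^\flat\otimes_{K^p}K=\tilde A$. The origin descends too, so $A^\flat$ is an abelian variety.

Transporting $A^\flat$ along the Frobenius isomorphism $K\cong K^p$ gives an abelian variety $A'$ over $K$ with
\[
A'^{(p)}=\tilde A,\qquad F_{A'}\big(A'(K)\big)=A^\flat(K^p).
\]
Homomorphisms of abelian varieties descend along purely inseparable extensions, so $\varphi'=\psi^{(p)}$ for a purely inseparable isogeny $\psi\colon A'\to A$. From $\psi^{(p)}\varphi\psi=F_A\psi=\psi^{(p)}F_{A'}$ we get $\varphi\psi=F_{A'}$. Finally $h(\tilde A)=p\,h(A')$, so \eqref{Eq: Degree} says that $h(A')<h(A)$.

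\subsection{Lifting rational points}
Consider the two $K^p$-algebra maps $x\mapsto x+dx$ and $x\mapsto x$ from $K'$ to the square-zero extension $K'\oplus\Omega_{K'/k}$. They send a point $Q\in\tilde A(K)=A^\flat(K)$ to two points of $A^\flat$, whose difference is an element
\[
\partial Q\in\Lie\tilde A\otimes_K\Omega_{K'/k}.
\]
This is the Artin--Milne map. It is additive, it commutes with homomorphisms defined over $K^p$, and its kernel is $A^\flat(K^p)$.

The element $\partial Q$ is a global section of $\Lie\tilde\cA\otimes\Omega_{B'}(S)$; see \cite[\S1]{Rossler}. We recall the reason. Let $\OO_w$ be the completed local ring at $w\in B'$, with uniformizer $\pi$. The model $\tilde\cA=\cA'^{(p)}$ is defined over $\OO_w^p$, so $\partial$ takes regular values on $\tilde\cA(\OO_w)$. This settles the case $w\notin S$. For $w\in S$, the Raynaud uniformization of $\tilde A$ is the Frobenius pullback of that of $A'$, so it commutes with $\partial$. Every local point is the sum of a point of $\tilde\cA(\OO_w)$ and the image of $\pi$ under a cocharacter of the uniformizing torus. On $\mathbb G_m$ we have $\partial\pi=d\pi/\pi$, so the pole is at most simple.

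Now let $P\in A(K)$ and $Q=\varphi(P)$. Then $d\varphi'(\partial Q)=\partial(F_A(P))=0$. By \eqref{Eq: Lie}, $\partial Q$ lies in $\Hom(E,\Omega_{B'}(S))$, and this group is zero because $\mu_{\min}(E)>\chi$. Hence $\varphi(P)=F_{A'}(P')=\varphi(\psi(P'))$ for some $P'\in A'(K)$. Purely inseparable isogenies are injective on points, so $P=\psi(P')$, and $\psi$ is bijective on $K$-points. This proves Proposition~\ref{Prop: Step} and the Descent Lemma.

\section{Uniform estimates}\label{Sec: Uniform}

In this section $(A,\lambda)$ is \emph{principally} polarized of dimension $g$, and $K_\ell=K(A[\ell])$. Let $L$ be the cube of the pullback of the Poincar\'e bundle by $(1,\lambda)$. It is symmetric, rigidified, defined over $K$, and induces $6\lambda$. It is very ample, and $\bigoplus_n H^0(A,L^n)$ is generated in degree one \cite{Mumford}. Degrees of subvarieties are taken with respect to $L$, and are invariant under translation. Put $N=6^g-1$.

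\subsection{Canonical metrics}
Extend $v$ to an algebraic closure $\Kv$ of $K_v$. The canonical metric on $L$ is the unique bounded metric for which the rigidified isomorphisms $[a]^*L\cong L^{a^2}$ are isometries. We write it additively, so that an element $\xi$ of a fiber of $L^n$ has a valuation $v(\xi)$. If $y\in A(K)$ and $0\neq\xi\in y^*L^n$, then
\begin{equation}\label{Eq: Product}
\sum_v v(\xi)=n\,\hh_L(y)=6n\,\hh_\lambda(y).
\end{equation}

Suppose that $A$ is semistable over a finite extension $K'_w$ of $K_v$ of degree $e$, and that its component group there has order $\phi$. Then
\begin{equation}\label{Eq: Denominator}
v(\xi)\in\frac1{e\phi^2}\ZZ\qquad\text{for }y\in A(K'_w),\ 0\neq\xi\in y^*L .
\end{equation}
Indeed, $L$ extends to a rigidified bundle on the identity component of the N\'eron model. The isomorphism $[2]^*L\cong L^4$ extends as well, so this model computes the canonical metric at its integral points, and $\phi y$ is such a point. In particular all the valuations $v(\xi)$ are rational.

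\begin{lemma}\label{Lem: Moduli}
There are a constant $C=C(g,p)$, integers $c_v\geq0$ with $\sum_v c_v\leq C\,h(A)$, and a basis $x_0,\dots,x_N$ of $H^0(A_{K_\ell},L)$ for which the following statements hold. In each, $v$ is any place of $K$, the field $K_\ell$ is embedded in $\Kv$ in any way over $K$, and $y$ is any point of $A(\Kv)$.
\begin{enumerate}
\item[(a)] We have $\left|\min_i v(x_i(y))\right|\leq c_v$.
\item[(b)] For each $n\geq1$, the space $H^0(A_{K_\ell},L^n)$ has a spanning set, independent of $v$ and of the embedding, whose members $s$ satisfy $v(s(y))\geq-Cc_v\log(2n)$.
\item[(c)] The component group of $A$ over $K_\ell K_v$ has order at most $C(1+c_v)^g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $n_0=4g+5$. We first note that the multiplication map
\begin{equation}\label{Eq: Koszul}
H^0(L^{n-4})\otimes[2]^*H^0(L)\longrightarrow H^0(L^n)
\end{equation}
is surjective for $n\geq n_0$. To see this, choose $g+1$ elements of $[2]^*H^0(L)\subset H^0(L^4)$ with no common zero, and twist their Koszul complex by $L^n$. All of its terms are sums of positive powers of $L$, so it remains exact on global sections.

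Let $\cM$ be the moduli scheme over $\overline\FF_p$ of principally polarized abelian varieties of dimension $g$ with level $\ell$ structure, and let $z\in\cM(K_\ell)$ represent $A$. A power of the Hodge line bundle embeds the minimal compactification of $\cM$ in projective space, and the height of $z$ in this embedding is a fixed multiple of $[K_\ell:K]\,h(A)$ \cite[V.2.5]{FC}. The degree $[K_\ell:K]$ is bounded. A regular function $u$ on an open subset $U\subset\cM$ is given, on each member of a finite open cover of $U$, by a ratio of two forms of the same degree. Hence
\begin{equation}\label{Eq: Function}
\deg u(z)\leq C_u\,h(A)\qquad\text{whenever }z\in U(K_\ell).
\end{equation}

Cover $\cM$ by finitely many affine open sets over each of which the direct image of the universal bundle $L$ has a basis $x_0,\dots,x_N$. By generation in degree one and \eqref{Eq: Koszul}, over each of them there are identities
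\[
[2]^*x_i=F_i(x),\qquad x_i^{n_0}=\sum_j G_{ij}(x)\,[2]^*x_j ,
\]
where $F_i$ and $G_{ij}$ are forms with regular coefficients. Specialize these at $z$. If $c_v$ bounds the orders of the poles of all the coefficients at the places above $v$, then the function $\theta(y)=\min_i v(x_i(y))$ satisfies $|\theta(2y)-4\theta(y)|\leq c_v$. Since $\theta$ is bounded, this gives (a). By \eqref{Eq: Function} we may take $\sum c_v\leq C\,h(A)$.

By \eqref{Eq: Koszul}, $H^0(L^n)$ is spanned by products $u\cdot[2]^*s'$, where $u$ is a monomial in the $x_i$ of degree less than $n_0$, and $s'\in H^0(L^{n'})$ with $n'\leq n/4$. So (b) follows from (a) by induction on $n$. This is the construction of \cite{Baker, Looper}.

For (c), fix a smooth projective toroidal compactification of $\cM$, with reduced boundary divisor $\mathcal D$ \cite[IV.6.7, V.5.8]{FC}. Let $a_w$ be the intersection multiplicity of $z$ with $\mathcal D$ at a place $w$ of $K_\ell$. Applying \eqref{Eq: Function} to finitely many local equations of $\mathcal D$ gives $\sum a_w\leq C\,h(A)$. The monodromy pairing of $A$ at $w$ is a combination of the generators of one cone of the toroidal decomposition, with nonnegative coefficients whose sum is $a_w$. There are finitely many cones up to $\GL_g(\ZZ)$, and the order of the component group is the discriminant of the pairing modulo its radical \cite[III.8]{FC}. This order is thus at most $C(1+a_w)^g$. It remains to add $\sum_{w\mid v}a_w$ to $c_v$.
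\end{proof}

\subsection{A zero estimate}
The next lemma is of the type introduced by Masser and W\"ustholz \cite{MW}. We include a proof that works in every characteristic.

\begin{lemma}\label{Lem: Zero}
For every function $\Psi\colon\ZZ_{>0}\to\ZZ_{>0}$ there is a constant $C=C(g,\Psi)$ with the following property. For each $P\in A(K)$ there are integers $1\leq e,M\leq C$ and an abelian subvariety $Y\subset A$ over $K$, of degree at most $C$ and containing $eP$, such that every section of $L^{\Psi(\deg Y)}$ vanishing at $eP,2eP,\dots,MeP$ vanishes on $Y$.
\end{lemma}

\begin{proof}
We begin with a claim. Let $Q\in A(K)$, let $Z\subset A_{\overline K}$ be an irreducible subvariety of degree at most $D$, and let $0<\eta\leq1$. Suppose that $M$ is large enough in terms of $g,D,\eta$, and that $jQ\in Z$ for at least $\eta M$ integers $j\in[1,M]$. We claim that a positive multiple $e'Q$ lies in an abelian subvariety over $K$ of dimension at most $\dim Z$, where $e'$ and the degree of this subvariety are bounded in terms of $g,D,\eta$.

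We use induction on $\dim Z$. At least $\eta M/2$ of the gaps between consecutive such integers $j$ are at most $4/\eta$. So for some $1\leq b\leq4/\eta$, there are at least $\eta^2M/8$ values of $j$ with $jQ\in Z\cap(Z-bQ)$. If $Z\neq Z-bQ$, this intersection is nonempty of smaller dimension, and the degrees of its components have sum at most $D^2$ by B\'ezout's theorem. We apply the inductive hypothesis to the component that accounts for the most values of $j$.

If $Z=Z-bQ$, then $bQ$ lies in the common stabilizer $T$ of the Galois conjugates of $Z$. The group $T$ is an intersection of translates of these conjugates, so it is cut out in $\PP^N$ by forms of degree at most $D$. The degrees of its components therefore have sum at most $D^N$. Its reduced identity component is Galois stable, has dimension at most $\dim Z$, and contains a bounded multiple of $bQ$. This proves the claim.

Now start with $Y=A$ and $Q=P$, and put $n=\Psi(\deg Y)$. Choose $M$ as in the claim for $D=n\deg Y$ and $\eta=1/D$. Suppose that a section of $L^n$ vanishes at $Q,\dots,MQ$ but not on $Y$. Then the claim applies to a component of its zero locus in $Y$. We may thus replace $Y$ by an abelian subvariety of smaller dimension and bounded degree, and $Q$ by a bounded multiple. This can happen at most $g$ times.
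\end{proof}

\section{Proof of Proposition~\ref{Prop: Conductor}}\label{Sec: Conductor}

We keep the notation of \S\ref{Sec: Uniform}; in particular, $A$ is principally polarized until the last paragraph of this section. Let $Y\subset A$ be an abelian subvariety over $K$ of dimension $r\geq1$, and let $\Sigma\subset Y(K)$ be finite and nonempty. Let $R_n$ be the image of $H^0(A,L^n)$ in $H^0(Y,L^n)$. For $s\in R_n\otimes\Kv$ put
\[
v_Y(s)=\inf_{y\in Y(\Kv)}v(s(y)),\qquad v_\Sigma(s)=\min_{y\in\Sigma}v(s(y)).
\]
The failure of $\Sigma$ to be equidistributed at $v$ is measured by
\[
\delta_v(n)=\sup\big\{v_\Sigma(s)-v_Y(s)\ :\ 0\neq s\in R_n\otimes\Kv\big\}\in[0,\infty].
\]
We bound the sum of these numbers from above, and then bound each one from below by the ramification of the torsion of $Y$.

\subsection{The global bound}

\begin{lemma}\label{Lem: Global}
Let $n_1\geq1$ and $\varepsilon>0$. There are a multiple $n$ of $n_1$ and a constant $C$, depending only on $g$, $p$, $n_1$, $\varepsilon$ and $\deg Y$, such that if no nonzero element of $R_n$ vanishes on $\Sigma$, then
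\[
\sum_v\delta_v(n_1)\leq\varepsilon\,h(A)+C\max_{y\in\Sigma}\hh_L(y).
\]
\end{lemma}

\begin{proof}
Let $q=4^j$ and $n=2bqn_1$, where the positive integers $j$ and $b$ will be chosen at the end. Put $d=\dim R_n$ and $d'=\binom{b+r}{r}$. Choose a basis $s_1,\dots,s_d$ of $R_n\otimes K_\ell$ from the spanning set in Lemma~\ref{Lem: Moduli}(b). By hypothesis there are $y_1,\dots,y_d\in\Sigma$ with
\[
\Delta=\det\big(s_i(y_{i'})\big)\neq0 .
\]

Fix $v$ and an embedding $K_\ell\to\Kv$, and put $c=n_1c_v$. Let $s\in R_{n_1}\otimes\Kv$ and $y\in Y(\Kv)$ be such that $s(y)\neq0$ and $\delta:=v_\Sigma(s)-v(s(y))\geq0$. The number $\delta$ is finite because $s^{n/n_1}$ does not vanish on $\Sigma$, and $\delta_v(n_1)$ is the supremum of all such $\delta$. From the single section $s$ we construct a subspace $W\subset R_n\otimes\Kv$ of dimension $d'$ such that
\begin{equation}\label{Eq: Gain}
v_\Sigma(u)-v_Y(u)\geq b(q\delta-4c)\qquad\text{for }0\neq u\in W.
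\end{equation}

The sections $z_i=([2^j]^*x_i)^{n_1}$ of $L^{qn_1}$ satisfy $|\min_i v(z_i)|\leq c$ at every point, by Lemma~\ref{Lem: Moduli}(a). Let $t$ be a scalar multiple of $s^q$ with $v(t(y))=-c$. Then $v_\Sigma(t)=q\delta-c$. The morphism
\[
(t:z_0:\dots:z_N)\colon Y_{\Kv}\longrightarrow\PP^{N+1}
\]
is finite. The reduction of its image is therefore of pure dimension $r$, and each of its closed points is the reduction of a point of $Y(\Kv)$. The coordinate $t$ does not vanish at the reduction of $y$. Let $Z$ be a component through that point. Since $\dim Z=r$, we can find $d'$ monomials of degree $b$ in $t,z_0,\dots,z_N$ that are linearly independent on $Z$. Let $W$ be their span multiplied by $t^b$.

Let $G$ be a linear combination of these monomials whose coefficients have minimum valuation zero. The reduction of $tG$ is not identically zero on $Z$, so for some $y'\in Y(\Kv)$ we have
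\[
v\big((t^bG)(y')\big)=2b\min\big\{v(t(y')),v(z_0(y')),\dots,v(z_N(y'))\big\}\leq2bc .
\]
On the other hand $v_\Sigma(t^bG)\geq b(q\delta-c)-bc$. This proves that $\dim W=d'$ and that \eqref{Eq: Gain} holds.

The module spanned by $s_1,\dots,s_d$ over the valuation ring of $\Kv$ has a basis that contains a basis of $W$. All of its elements satisfy $v_Y\geq-Cc_v\log(2n)$, and the change of basis does not affect $v(\Delta)$. Using \eqref{Eq: Gain} and taking the supremum over $\delta$, we get
\[
v(\Delta)\geq d'b\big(q\,\delta_v(n_1)-4n_1c_v\big)-d\,Cc_v\log(2n).
\]
Average this over the embeddings of $K_\ell$ and sum over $v$. By \eqref{Eq: Product} and the product formula, the left side becomes $n\sum_i\hh_L(y_i)$.

The linear system $R_n$ embeds $Y$ as a nondegenerate variety of degree $n^r\deg Y$ in $\PP^{d-1}$, so $d\leq n^r\deg Y+r$. Hence $d/d'\leq\kappa:=g!\big((2qn_1)^g\deg Y+g\big)$, a bound that does not involve $b$. We conclude that
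\[
\sum_v\delta_v(n_1)\leq\left(\frac{4n_1}{q}+\frac{\kappa\,C\log(4bqn_1)}{bq}\right)\sum_vc_v+2n_1\kappa\max_{y\in\Sigma}\hh_L(y).
\]
Since $\sum c_v\leq C\,h(A)$, it suffices to take first $q$ and then $b$ sufficiently large.
\end{proof}

\subsection{The local bound}
Translation by an $m$-torsion point is an automorphism of the dynamical system $[m+1]$. We use the principle that such automorphisms are integral, and that those of order prime to $p$ survive reduction. For self-maps of $\PP^1$ with good reduction this is the Reduction Lemma of \cite{FMV}. Here integrality holds up to an error $\delta_v(n)$.

\begin{lemma}\label{Lem: Local}
Let $m\geq2$ be prime to $p$, and let $n$ be a multiple of $m$. There is a constant $C=C(g,m)$ such that
\[
\rho_v(Y,m)\leq C\big(\delta_v(n)+1\big).
\]
If the nonzero elements of the $K_v$-lines $y^*L^n$, for $y\in\Sigma$, all have integer valuation, then $\rho_v(Y,m)\leq C\,\delta_v(n)$.
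\end{lemma}

\begin{proof}
We may assume that $\delta=\delta_v(n)$ is finite. Put $\eta=0$ under the integrality hypothesis, and $\eta=1$ otherwise. Let $K'$ be the unique extension of degree $m$ of $K_v(Y[m])$. It is Galois over $K_v$, of degree bounded in terms of $g$ and $m$. Let $\OO'$ be its valuation ring and $\pi$ a uniformizer.

For $a\in Y[m]$ let $\tau_a$ be translation by $a$ on $A$. There is an isomorphism $\tau_a^*L^m\cong L^m$ over $K_v(Y[m])$. Its $m$-th iterate is a scalar, which we make equal to $1$ by rescaling over $K'$. The isomorphism shifts valuations by a bounded function $u$ on $A(\Kv)$. Since $\tau_a$ commutes with $[m+1]$, the difference $u((m+1)y)-(m+1)^2u(y)$ is constant. So $u$ is constant, and our rescaling forces $u=0$. We obtain an automorphism $U_a$ of $R_n\otimes K'$ that preserves $v_Y$.

Since $\delta$ is finite, evaluation on $\Sigma$ is injective, and
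\[
\Lambda=\{s\in R_n\otimes K_v: v_\Sigma(s)\geq0\}
\]
is a lattice. It is the preimage of a direct sum of lattices in the lines $y^*L^n$, each generated by an element with valuation in $[0,\eta]$. By flatness, $\Lambda'=\Lambda\otimes\OO'$ is the preimage of the extension of this direct sum. Hence $v_\Sigma\geq0$ on $\Lambda'$, and $v_\Sigma\leq\eta$ on $\Lambda'\smallsetminus\pi\Lambda'$. For $s\in\Lambda'$ we have
\[
v_\Sigma(U_a^{\pm1}s)\geq v_Y(U_a^{\pm1}s)=v_Y(s)\geq-\delta .
\]
Write the $U_a^{\pm1}$ as matrices in a basis of $\Lambda$, and let $-\beta$ be the least valuation of any of their entries. We have shown that $0\leq\beta\leq\delta+\eta$.

For $\sigma\in\Gal(K'/K_v)$ put $i(\sigma)=v(\sigma\pi-\pi)$, so that $v(\sigma x-x)\geq i(\sigma)$ for $x\in\OO'$. Every matrix entry $x$ is a quotient of two elements of $\OO'$ with denominator of valuation $\beta$, and so $v(\sigma x-x)\geq i(\sigma)-2\beta$. Thus, if $T=\sigma(U_a)U_a^{-1}$, the entries of
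\[
T-1=\big(\sigma(U_a)-U_a\big)U_a^{-1}
\]
have valuation at least $i(\sigma)-3\beta$.

Suppose that $\sigma a\neq a$. Our basis is rational over $K_v$, so $T$ is induced by a lift of the translation by $\sigma a-a$. Hence $T^m$ is a scalar. But $T$ is not a scalar, because $R_n$ embeds $Y$. So $T$ has two eigenvalues whose ratio is a nontrivial $m$-th root of unity, and they cannot both reduce to $1$. It follows that $i(\sigma)\leq3\beta$.

By transitivity of the different, $\rho_v(Y,m)$ is the sum of $i(\sigma)$ over those $\sigma$ that act nontrivially on $Y[m]$. It is therefore at most $3[K':K_v](\delta+\eta)$.
\end{proof}

\subsection{Conclusion of the proof}
Fix $\varepsilon>0$. Call a place $v$ \emph{large} if $c_v>1/\varepsilon$, and \emph{small} otherwise. There are at most $C(g,p)\,\varepsilon\,h(A)$ large places. At the small places, the orders of the component groups in Lemma~\ref{Lem: Moduli}(c) are at most an integer $\phi_0=\phi_0(g,p,\varepsilon)$. Given $Y$ and $\Sigma$, let $m$ be the least power of $\ell$ exceeding $\phi_0(\deg Y)^2$, and put
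\[
n_1=m\,(\phi_0!)^2\,\big|\GL_{2g}(\FF_\ell)\big| .
\]
By \eqref{Eq: Denominator}, the integrality hypothesis of Lemma~\ref{Lem: Local} holds for $L^{n_1}$ at every small place.

Let $v$ be a small place at which $Y$ has bad reduction. We claim that $Y[m]$ is ramified at $v$. If not, then $Y[m]\subset Y(K_v)$, so $Y$ is semistable at $v$, with some toric rank $r'\geq1$. The $m$-torsion of the identity component of its reduction is $(\ZZ/m)^{2r-r'}$. The component group of $Y$ over $K_\ell K_v$ therefore contains an element of order $m$. Now let $\nu\leq(\deg Y)^2$ be the degree of the polarization that $\lambda$ induces on $Y$. Multiplication by $\nu$ on $Y$ factors through the inclusion $Y\to A$. Hence this component group is killed by a positive integer that is at most $\nu\phi_0<m$, a contradiction.

Thus $\rho_v(Y,m)\geq1/2$ at such a place. By \eqref{Eq: rho f} and Lemma~\ref{Lem: Local}, at every small place we have
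\[
f_v(Y)\leq8g\,\rho_v(Y,m)\leq C(g,m)\,\delta_v(n_1).
\]
At a large place we apply Lemma~\ref{Lem: Local} with $\ell$ in place of $m$, and find that
\[
f_v(Y)\leq C(g,\ell)\big(\delta_v(n_1)+1\big).
\]
Summing over all places gives
\begin{equation}\label{Eq: Sum}
f(Y)\leq C_1\,\varepsilon\,h(A)+C_2\sum_v\delta_v(n_1),
\end{equation}
where $C_1$ depends only on $g$ and $p$, and $C_2$ depends only on $g$, $p$, $\varepsilon$ and $\deg Y$.

Let $\Psi(\deg Y)$ be the integer $n$ that Lemma~\ref{Lem: Global} associates with $n_1$ and $\varepsilon/C_2$. The function $\Psi$ depends only on $g$, $p$ and $\varepsilon$. Apply Lemma~\ref{Lem: Zero} to $\Psi$ and $P$ to obtain $e$, $M$ and $Y$. If $Y=0$ there is nothing to prove. Otherwise take $\Sigma=\{eP,\dots,MeP\}$. By \eqref{Eq: Sum} and Lemma~\ref{Lem: Global},
\[
f(Y)\leq(C_1+1)\,\varepsilon\,h(A)+C(g,p,\varepsilon)\,\hh_\lambda(P).
\]
Rescaling $\varepsilon$ proves the proposition for principal polarizations.

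For a general polarization $\lambda$ we use Zarhin's trick \cite{Zarhin}, \cite[IX.1]{MB85}. Choose a $4\times4$ integer matrix $\alpha$ such that $\alpha^t\alpha$ is a scalar congruent to $-1$ modulo $\deg\lambda$. The kernel of the isogeny
\[
A^4\times A^4\longrightarrow X=(A^\vee)^4\times A^4,\qquad(x,y)\longmapsto(\lambda x,\ y-\alpha x),
\]
is maximal isotropic for the product polarization, which therefore descends to a principal polarization of $X$. Taking $x=0$ shows that this restricts to $\lambda$ on the last factor $A$ of $X$. So $P$, viewed in that factor, has height $\hh_\lambda(P)$. Moreover $h(X)=8h(A)$, because $h(A^\vee)=h(A)$ \cite[IX.2.4]{MB85}. Apply the principally polarized case to $X$ with $\varepsilon/8$, and project the resulting subvariety to the last factor. The image contains $eP$, and its conductor is no larger. This completes the proof of Proposition~\ref{Prop: Conductor}.

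\section{Proof of Theorem~\ref{Thm: Main}}\label{Sec: Main}

We first treat the rational function field $K_0=k(t)$.

\begin{lemma}\label{Lem: Line}
There is a constant $C=C(g,p)$ with the following property. If $(A,\lambda)$ is a polarized abelian variety of dimension at most $g$ over $K_0$ and $P\in A(K_0)$, then some positive multiple of $P$ lies in an abelian subvariety $Y\subset A$ over $K_0$ with $f(Y)\leq C\,\hh_\lambda(P)$.
\end{lemma}

\begin{proof}
We use induction on $\dim A$, the case $A=0$ being trivial. Let $\psi\colon A'\to A$ be given by the Descent Lemma. Then $h(A')\leq C_0f(A)$, where $C_0=4g^2(2p)^{2g+1}$. Write $P=\psi(P')$ with $P'\in A'(K_0)$, and give $A'$ the polarization $\psi^*\lambda$. The height of $P'$ is then $\hh_\lambda(P)$. We have no bound for the degree of $\psi^*\lambda$, but Proposition~\ref{Prop: Conductor} does not need one. With $\varepsilon=1/(2C_0)$, it gives a bounded integer $e$ and an abelian subvariety $Y'\subset A'$ containing $eP'$ such that
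\[
f(Y')\leq\tfrac12f(A)+C\,\hh_\lambda(P).
\]
If $Y'=A'$, then $f(Y')=f(A)$, so $f(A)\leq2C\,\hh_\lambda(P)$ and we take $Y=A$. Otherwise we apply the inductive hypothesis to $\psi(Y')$ and to the point $eP$, whose height is $e^2\hh_\lambda(P)$.
\end{proof}

Now let $K$, $A$, $\lambda$ and $P$ be as in Theorem~\ref{Thm: Main}. In what follows, constants depend only on $g$, $p$ and $\gamma$. A nonconstant function $t\in K$ of least degree is not a $p$-th power, so $K$ is a separable extension of $K_0=k(t)$ of degree at most $\gamma$. Let $X$ be the Weil restriction of $A$ to $K_0$. Geometrically it is the product of the conjugates of $A$, and we give it the product polarization. The point $P$ corresponds to a point $Q\in X(K_0)$, whose height relative to $K_0$ equals $\hh_\lambda(P)$. By Lemma~\ref{Lem: Line}, some positive multiple $eQ$ lies in an abelian subvariety $Y\subset X$ with
\begin{equation}\label{Eq: fY}
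f(Y)\leq C\,\hh_\lambda(P).
\end{equation}
It remains to bound each of $1$, $f(A_P)$ and $\hmin(A_P)$ by a constant multiple of $f(Y)$.

Suppose that $f(Y)=0$. By the Descent Lemma, $eQ$ lifts to a $K_0$-point of an isogenous variety $Y'$ with $h(Y')=0$. The $\ell$-torsion of $Y'$ is unramified over $\PP^1$, hence rational, so $Y'$ is constant \cite[XI.4.5]{MB85}. Every morphism from $\PP^1_k$ to an abelian variety is constant, so the lifted point has height zero. This contradicts $\hh_\lambda(P)\neq0$. Therefore $f(Y)\geq1$.

Put $Z=X_Q$, which is contained in $Y$. The canonical homomorphism $X_K\to A$ sends $Q$ to $P$, so it maps $Z_K$ onto $A_P$. Hence
\[
f(A_P)\leq f(Z_K)\leq\gamma f(Y).
\]

Let $Z'$ be the reduced identity component of the kernel of $Z_{\overline K}\to A_{\overline K}$. It is defined over $K$. It is also defined over $K_0(Z[\ell])$, because it is the image of an endomorphism of $Z_{\overline K}$, and all endomorphisms are defined over that field \cite{Silverberg}. So $Z'$ is defined over $K_1=K\cap K_0(Z[\ell])$. The quotient $A_1=Z_{K_1}/Z'$ becomes isogenous to $A_P$ over $K$. By the Hurwitz formula and \eqref{Eq: rho f}, the genus of $K_1$ is at most $[K_1:K_0]f(Y)$, and $f(A_1)$ satisfies the same bound. Apply the Descent Lemma to $A_1$ over $K_1$, and then extend scalars to $K$, which multiplies the height by $[K:K_1]$. We obtain
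\[
\hmin(A_P)\leq 8g^2(2p)^{2g+1}\,\gamma\,f(Y).
\]
Together with \eqref{Eq: fY}, these three bounds prove Theorem~\ref{Thm: Main}.

\section{Examples}\label{Sec: Examples}

In this section we prove Theorem~\ref{Thm: Literal}. The Frobenius isogeny multiplies the height of a point and the Faltings height by the same factor. An isogeny that is inseparable in only one direction need not do so.

\subsection{Elliptic curves}
Let $E$ be an elliptic curve over $K$, and let $P\in E(K)$ have infinite order. It is enough to consider the principal polarization. We may assume that $h(E)>0$, and then $\hh(P)>0$. Let $\psi\colon E'\to E$ be given by the Descent Lemma, and write $P=\psi(P')$. Theorem~\ref{Thm: Main}, applied to $P'$, gives
\[
h(E')\leq 4(2p)^3\big(g_K+f(E')\big)\leq C(p,g_K)\,\hh(P').
\]
Up to isomorphism, $\psi$ is an iterate of Frobenius, say of degree $p^n$. Then $h(E)=p^nh(E')$ and $\hh(P)=p^n\hh(P')$. This proves part (a).

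\subsection{Counterexamples in higher dimension}
Let $g\geq2$. By a theorem of Ulmer \cite{Ulmer}, there is a non-isotrivial elliptic curve $E$ over $\FF_p(t)$ with $g$ independent rational points $Q_1,\dots,Q_g$. It is ordinary, its geometric endomorphism ring is $\ZZ$, and $h(E)>0$. So $Q=(Q_1,\dots,Q_g)$ generates a Zariski dense subgroup of $E^g$.

Let $J$ be a nilpotent Jordan block of size $g$. For $n\geq1$ put
\[
q=p^n,\qquad M=qI-J,\qquad T=M^tM .
\]
The matrix $T$ is positive definite and has determinant $q^{2g}$. Modulo $p$ it equals $J^tJ$, which has rank $g-1$. Its elementary divisors are therefore $1,\dots,1,q^{2g}$, and there is a primitive vector $w\in\ZZ^g$ with $Tw\equiv0\pmod{q^{2g}}$. The polarization $\lambda_T$ of $E^g$ defined by $T$ has kernel $w\cdot E[q^{2g}]$.

Let $G$ be the connected part of this kernel. It has order $q^{2g}$ and its Cartier dual is \'etale, so the commutator pairing is trivial on $G$. Hence $\lambda_T$ descends to a principal polarization $\lambda_n$ on
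\[
A_n=E^g/G\cong E^{(q^{2g})}\times E^{g-1}.
\]
Let $P_n$ be the image of $Q$. Its multiples are Zariski dense, and
\[
h(A_n)=(q^{2g}+g-1)\,h(E),\qquad \hh_{\lambda_n}(P_n)=\hh_{\lambda_T}(Q)=\sum_{i=1}^g\hh\big((MQ)_i\big)=O(q^2).
\]
This proves part (b).

\begin{remark}
The failure of \eqref{Eq: LS} does not depend on the product structure. Let $F$ be a totally real field of degree $g\geq2$ in which $p$ splits completely. Let $A$ be any geometrically simple ordinary abelian variety of dimension $g$ with $h(A)>0$, equipped with an action of $\OO_F$, an $\OO_F$-linear polarization $\lambda$, and a rational point of infinite order. Its Hodge bundle is a sum of line bundles $\omega_\fp$ indexed by the primes above $p$, and we choose $\fp$ with $\deg\omega_\fp>0$. If $n$ is a multiple of the narrow class number, the unit theorem provides a totally positive generator $\alpha$ of $\fp^n$ whose conjugates are all $O(p^{n/g})$. As above, $\lambda\alpha$ descends to the quotient of $A$ by the connected part of $A[\fp^n]$, and the image of the point has height $O(p^{n/g})$. By $n$ applications of \eqref{Eq: Lie}, the Faltings height of the quotient grows like $p^n$.
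\end{remark}

\end{document}
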